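\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper, hmargin={2.7cm,2.7cm},vmargin={3.3cm,3.3cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hpi}{\mathcal{H}_{\pi}}
\newcommand{\CS}{\pi(\Lambda)g}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\rel}{rel}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
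\DeclareMathOperator{\DInd}{DInd}
\DeclareMathOperator{\ev}{ev}

\title[Balian-Low type theorems on connected groups]{Balian-Low type theorems on connected unimodular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22D25, 22E27, 42C15, 46L80}
\keywords{Balian-Low type theorem, coherent frame, Dirac induction, discrete series, Riesz basis, strict density condition}

\begin{document}

\begin{abstract}
Let $\pi$ be an irreducible, square-integrable, projective representation of a connected, noncompact, unimodular group $G$, with formal dimension $d_\pi$. We prove that the orbit of a smooth vector, or of a vector whose matrix coefficient lies in the Wiener amalgam space, contains no Riesz basis. If $G$ is amenable, then frames in such an orbit satisfy $D^-(\Lambda)>d_\pi$ and Riesz sequences satisfy $D^+(\Lambda)<d_\pi$, with a gap that depends on $\Lambda$ only through the frame or Riesz bounds. The strict inequalities were previously known for nilpotent Lie groups. Examples show that the theorem fails for a group with two components, for a connected non-unimodular group, and for vectors that are merely integrable. The proof uses invariant measures on weak limits of translates and the $K$-theory class of a discrete series representation.
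\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a second countable, unimodular, locally compact group, and let $(\pi,\Hpi)$ be an irreducible, square-integrable, projective representation of $G$ with formal dimension $d_\pi$. A vector $g\in\Hpi$ and a discrete set $\Lambda\subseteq G$ determine the coherent system
\[
\CS=\{\pi(\lambda)g:\lambda\in\Lambda\}.
\]
When $G$ is amenable and $g$ is mildly localized, the Beurling densities $D^\pm(\Lambda)$ obey the following restrictions \cite{FGHKR,CvV,ER}:
\begin{align}
\CS \text{ is a frame for } \Hpi &\quad\Longrightarrow\quad D^-(\Lambda)\ge d_\pi, \label{eq:frame}\\
\CS \text{ is a Riesz sequence in } \Hpi &\quad\Longrightarrow\quad D^+(\Lambda)\le d_\pi. \label{eq:riesz}
\end{align}

A Balian-Low type theorem excludes equality in \eqref{eq:frame} and \eqref{eq:riesz} for well-behaved $g$. For irregular Gabor systems such theorems were proved in \cite{AFK,GOR}. Gr\"ochenig, Romero, Rottensteiner and van Velthoven \cite{GRRV} treated homogeneous groups by dilating $\Lambda$. Recently, Enstad and van Velthoven \cite{EvV} obtained the strict inequalities for smooth vectors on all connected, simply connected nilpotent Lie groups, by deforming $\pi$ through a scaling of its Kirillov orbit.

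The conditions \eqref{eq:frame} and \eqref{eq:riesz} are not tied to nilpotent groups. They apply, for instance, to the group $(\R^2\rtimes\R)\times\R$ of exponential growth that acts on $L^2(\R^2)$ by
\[
\pi(x,\omega,t,s)f(u,v)=e^{2\pi i(\omega u+sv)}e^{-t/2}f\big(e^{-t}(u-x),v-t\big).
\]
The question whether $\CS$ can be a Riesz basis does not even require amenability, and it includes the discrete series of semisimple groups. We settle both problems for all connected unimodular groups. The result concerns the \emph{regular} vectors of Definition~\ref{def:regular}. Every smooth vector of a Lie group is regular, and so is every $g$ for which $\langle g,\pi(\cdot)g\rangle$ lies in the amalgam space $W(L^\infty,L^1)$. The representation need not be integrable.

\begin{theorem}\label{thm:main}
Let $G$ be a connected, noncompact, unimodular, second countable, locally compact group. Let $(\pi,\Hpi)$ be an irreducible, square-integrable, projective representation of $G$, and let $g\in\Hpi\setminus\{0\}$ be regular.
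\begin{enumerate}[(i)]
\item There is no $\Lambda\subseteq G$ for which $\CS$ is a Riesz basis for $\Hpi$.
\end{enumerate}
If $G$ is amenable, then for all $0<A\le B<\infty$ there exists $\varepsilon=\varepsilon(\pi,g,A,B)>0$ with the following properties.
\begin{enumerate}[(i)]
\setcounter{enumi}{1}
\item If $\CS$ is a frame for $\Hpi$ with bounds $A,B$, then $D^-(\Lambda)\ge d_\pi+\varepsilon$.
\item If $\CS$ is a Riesz sequence with bounds $A,B$, then $D^+(\Lambda)\le d_\pi-\varepsilon$.
\end{enumerate}
\end{theorem}

The gap $\varepsilon$ must depend on the bounds, because on nilpotent groups there are frames and Riesz sequences arbitrarily close to the critical density \cite{BoV1,BoV2}. The next two consequences do not assume amenability. For the unit disc, the second one follows from the theorems of Seip \cite{Seip}.

\begin{corollary}\label{cor:main}
\begin{enumerate}[(i)]
\item Let $G$, $\pi$, $g$ be as in Theorem~\ref{thm:main} and let $\Lambda$ be a lattice in $G$. If $\CS$ is a frame, then $\vol(G/\Lambda)d_\pi<1$. If it is a Riesz sequence, then $\vol(G/\Lambda)d_\pi>1$.
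\item No standard weighted Bergman space on a bounded symmetric domain has a Riesz basis of normalized reproducing kernels.
\end{enumerate}
\end{corollary}

Noncompactness is clearly needed in Theorem~\ref{thm:main}. None of the other hypotheses can be dropped either.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}[(i)]
\item There is a noncompact, amenable, unimodular Lie group with two components and an irreducible, square-integrable representation with an orthonormal basis $\CS$, where $g$ is smooth and $D^\pm(\Lambda)=d_\pi$.
\item There is a connected, non-unimodular Lie group and an irreducible, square-integrable representation with an orthonormal basis $\CS$, where $g$ is smooth.
\item Let $N$ be a connected, simply connected nilpotent Lie group such that $G=N/Z(N)$ is non-abelian. Let $\pi$ be irreducible and square-integrable modulo $Z(N)$. Then there is a Riesz basis $\CS$ with $\langle g,\pi(\cdot)g\rangle$ integrable over $G$ and $D^+(\Lambda)=0$.
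\end{enumerate}
\end{theorem}

Parts (i) and (ii) reinterpret known bases, and part (iii) adapts a construction of Oussa \cite{Oussa}. Part (iii) also explains why our hypothesis on $g$ differs from that of \cite{GRRV}, where Theorem~1.1(i) and Corollary~1.2 are stated for all integrable vectors. In that generality they fail when $N/Z(N)$ is non-abelian. The passage from integrable to smooth vectors in \cite[Proposition~4.4]{GRRV} uses the inclusion $L^1*W^R(L^\infty,L^1)\subseteq W^R(L^\infty,L^1)$, which holds on abelian groups but not in general. The statement for smooth vectors is unaffected. Integrable vectors on abelian groups are covered by Corollary~\ref{cor:integrable}. We do not decide whether \eqref{eq:riesz} is strict for all integrable vectors on non-abelian groups.

The proof of Theorem~\ref{thm:main} deforms neither $\Lambda$ nor $\pi$. It has three ingredients.

(i) At the critical density, some weak limit of translates of $\Lambda$ yields a Riesz basis. We show this with invariant measures, which Enstad and Raum \cite{ER} brought into the subject. The underlying identity is a version of the relation between density and frame measure in \cite{BCHL,CvV}.

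(ii) A Riesz basis $\CS$ forces an integer attached to the $K$-theory class of $\pi$ to vanish. We call this integer the degree. The idea comes from the work of Ludewig and Thiang \cite{LT} on Wannier bases and Roe algebras.

(iii) The degree of a discrete series representation of a connected unimodular Lie group is never zero. This is the main step. It relies on the Connes--Kasparov isomorphism \cite{Kas,CEN} and the $L^2$-index theorem \cite{CM}, and it extends an argument of Lafforgue \cite{Laf} for semisimple groups.

Section~\ref{sec:prelim} fixes the notation and states the theorem on the degree. Section~\ref{sec:limits} treats weak limits at the critical density. Section~\ref{sec:BL} contains the proofs of the results above. The theorem on the degree is proved in the two appendices.

\section{Coherent systems and discrete series}\label{sec:prelim}

Unless stated otherwise, $G$ is second countable, locally compact and unimodular, with Haar measure $\mu$. We fix a symmetric, open, relatively compact neighborhood $U$ of $e$.

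\subsection{Discrete sets}
Discrete sets are locally finite, and they are allowed to have finite multiplicities. A set $\Lambda$ is \emph{relatively separated} if $\rel(\Lambda):=\sup_{x}\#(\Lambda\cap xU)<\infty$. Put $F^\sharp(x)=\sup_{u\in U}|F(xu)|$, so that $F\in W(L^\infty,L^1)$ means $F^\sharp\in L^1(G)$. Since $|F(\lambda)|\le F^\sharp$ on $\lambda U$, every $E\subseteq G$ satisfies
\begin{equation}\label{eq:sampling}
\sum_{\lambda\in\Lambda\cap E}|F(\lambda)|^2\le\frac{\rel(\Lambda)}{\mu(U)}\int_{EU}F^\sharp(x)^2\,d\mu(x).
\end{equation}

Write $\partial_QE=EQ\cap(G\setminus E)Q$. A \emph{strong F\o lner sequence} consists of relatively compact Borel sets $F_n$ of positive measure such that $\mu(\partial_QF_n)/\mu(F_n)\to0$ for every open, relatively compact $Q$. Such sequences exist when $G$ is amenable; see \cite{PRS}. We fix any one of them and set
\[
D^-(\Lambda)=\liminf_{n\to\infty}\inf_{x\in G}\frac{\#(\Lambda\cap xF_n)}{\mu(F_n)},\qquad
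D^+(\Lambda)=\limsup_{n\to\infty}\sup_{x\in G}\frac{\#(\Lambda\cap xF_n)}{\mu(F_n)}.
\]
In a homogeneous group, any sequence of balls with radii tending to infinity qualifies. Our results therefore apply to the densities used in \cite{GRRV}.

\subsection{Projective and square-integrable representations}
A \emph{projective representation} is a Borel map $\pi:G\to\mathcal U(\Hpi)$, with $\Hpi$ separable, that induces a continuous homomorphism into $\mathcal U(\Hpi)/\T$. It lifts to an ordinary representation of the locally compact central extension
\[
\widetilde G=\{(x,u)\in G\times\mathcal U(\Hpi):u\in\T\pi(x)\}.
\]
This group is unimodular, and it is connected, or a Lie group, if $G$ is. Smooth vectors of $\pi$ are by definition smooth vectors for $\widetilde G$.

Put $V_gf(x)=\langle f,\pi(x)g\rangle$. An irreducible $\pi$ belongs to the (projective) \emph{discrete series} if $V_gg\in L^2(G)$ for some $g\ne0$. In that case
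\begin{equation}\label{eq:OR}
\|V_gf\|_{L^2}^2=d_\pi^{-1}\|f\|^2\|g\|^2,\qquad f,g\in\Hpi.
\end{equation}
With $\pi(k)=\int_Gk(x)\pi(x)\,d\mu(x)$, this gives the reproducing formula $f=d_\pi\|g\|^{-2}\pi(V_gf)g$. If $\pi$ is an ordinary discrete series representation, then its kernel and the center of $G$ are compact, because $|V_gg|$ is invariant under both.

\subsection{Regular vectors}
Let $\pi$ be a projective discrete series representation. The \emph{G\aa rding space} $\mathcal G_\pi$ is the span of the vectors $\pi(k)h$, where $h\in\Hpi$ and $k$ is a bounded Borel function of compact support. Define
\[
\|g\|_\sharp=\sup_{\|f\|\le1}\|(V_gf)^\sharp\|_{L^2}\in[0,\infty].
\]

\begin{definition}\label{def:regular}
A vector $g\in\Hpi$ is \emph{regular} if $\inf\{\|g-g'\|_\sharp:g'\in\mathcal G_\pi\}=0$.
\end{definition}

\begin{lemma}\label{lem:regular}
Regular vectors satisfy $\|g\|_\sharp<\infty$. A vector $g$ is regular if $V_gg\in W(L^\infty,L^1)$, or if $G$ is a Lie group and $g$ is smooth.
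\end{lemma}
\begin{proof}
For $u\in U$ we have $|V_{\pi(k)h}f(xu)|\le\int_G|k(u^{-1}y)|\,|V_hf(xy)|\,d\mu(y)$. The inequalities of Cauchy--Schwarz and Minkowski, together with \eqref{eq:OR}, give
\begin{align}
\|\pi(k)h\|_\sharp&\le d_\pi^{-1/2}\mu(U\supp k)^{1/2}\|k\|_{L^2}\|h\|,\label{eq:g2}\\
\|\pi(k)h\|_\sharp&\le d_\pi^{-1/2}\big\|\sup\nolimits_{u\in U}|k(u\,\cdot)|\big\|_{L^1}\|h\|.\label{eq:g1}
\end{align}
The first claim follows from \eqref{eq:g2}.

Suppose that $g\neq0$ and $V_gg\in W(L^\infty,L^1)$. Then $g=\pi(k)g$ with $k=d_\pi\|g\|^{-2}V_gg$, and $\sup_{u\in U}|k(uy)|=k^\sharp(y^{-1})$ is integrable. Truncate $k$ to large compact sets. By \eqref{eq:g1} and dominated convergence, $g$ is regular.

Smooth vectors lie in $\mathcal G_\pi$ by the Dixmier--Malliavin theorem \cite{DM}, applied to $\widetilde G$.
\end{proof}

Let $C_{g,\Lambda}f=(V_gf(\lambda))_{\lambda\in\Lambda}$. The system $\CS$ is a \emph{frame} with bounds $A,B$ if $A\le C_{g,\Lambda}^*C_{g,\Lambda}\le B$. It is a \emph{Riesz sequence} with bounds $A,B$ if $A\le C_{g,\Lambda}C_{g,\Lambda}^*\le B$. It is a \emph{Riesz basis} if $C_{g,\Lambda}:\Hpi\to\ell^2(\Lambda)$ is bounded and invertible. For $g\ne0$ we have
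\begin{equation}\label{eq:bessel}
c_g\rel(\Lambda)\le\|C_{g,\Lambda}\|^2\le\mu(U)^{-1}\rel(\Lambda)\|g\|_\sharp^2,
\end{equation}
where $c_g>0$ does not depend on $\Lambda$. The upper bound is \eqref{eq:sampling}. For the lower bound, apply $C_{g,\Lambda}$ to the vectors $\pi(x)g$ and use that $|V_gg|\ge\|g\|^2/2$ near $e$.

\subsection{The degree of a discrete series representation}\label{sec:degree}
Let $G$ be a connected unimodular Lie group and let $\rho$ be an ordinary discrete series representation. By a theorem of Green \cite{Green}, $\rho$ is an open point of the reduced dual. Thus $C_r^*(G)$ has an ideal $J_\rho$ that $\rho$ maps isomorphically onto the compact operators $\cK(\cH_\rho)$.

Let $p_\rho$ be a minimal projection in $J_\rho$ and let $[\rho]\in K_0(C_r^*(G))$ be its class. In any representation of $C_r^*(G)$, the rank of $p_\rho$ is the multiplicity of $\rho$. The operators $\rho(k)$, $k\in C_c(G)$, are Hilbert--Schmidt. Hence $\rho$ induces a homomorphism $\rho_*:K_0(C_r^*(G))\to\Z$ with $\rho_*[\rho]=1$.

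By a \emph{$G$-algebra} we mean a separable $C^*$-algebra with a continuous action of $G$. The following theorem is proved in Appendix~\ref{app:degree}.

\begin{theorem}\label{thm:degree}
Let $\rho$ be a discrete series representation of a connected unimodular Lie group $G$. After replacing $G$ by a finite connected cover, there are homomorphisms
\[
\delta_{\cB}:K_0(\cB\rtimes_rG)\to K_0(\cB),
\]
defined for all $G$-algebras $\cB$ and natural with respect to equivariant $*$-homomorphisms, such that the degree $\delta_\C[\rho]\in\Z$ is nonzero.
\end{theorem}

\section{Frames and Riesz sequences at the critical density}\label{sec:limits}

In this section $G$ need not be connected. We fix a projective discrete series representation $\pi$, a regular vector $g\ne0$, and constants $0<A\le B$.

\subsection{Weak limits of translates}
We identify a discrete set $\Gamma$ with the measure $\sum_{\gamma\in\Gamma}\delta_\gamma$ and use the vague topology. Let $\mathcal F$ and $\mathcal R$ consist of those $\Gamma$ for which $\pi(\Gamma)g$ is a frame, respectively a Riesz sequence, with bounds $A,B$. Put $S_\Gamma=C_{g,\Gamma}^*C_{g,\Gamma}$. Then $S_{x\Gamma}=\pi(x)S_\Gamma\pi(x)^*$.

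\begin{lemma}\label{lem:compact}
The spaces $\mathcal F$ and $\mathcal R$ are compact, metrizable and invariant under left translations. On both of them, $\Gamma\mapsto S_\Gamma$ is weakly continuous.
\end{lemma}
\begin{proof}
Invariance is clear. By \eqref{eq:bessel}, both spaces lie in the compact metrizable space $\{\Gamma:\rel(\Gamma)\le B/c_g\}$. By \eqref{eq:sampling} and Lemma~\ref{lem:regular}, the tails of the series $\langle S_\Gamma f,f\rangle=\sum_\gamma|V_gf(\gamma)|^2$ are small uniformly on this space. Hence the sum is continuous in $\Gamma$, and $\mathcal F$ is closed.

If $\Gamma_n\to\Gamma$, then every finite subfamily of $\Gamma$ is a limit of subfamilies of $\Gamma_n$. The corresponding vectors converge up to phase factors. Hence $\mathcal R$ is closed.
\end{proof}

Let $\cX\in\{\mathcal F,\mathcal R\}$ and let $\PP$ be a $G$-invariant Borel probability measure on $\cX$. By the uniqueness of Haar measure there is a number $D(\PP)\geq0$, the \emph{intensity} of $\PP$, such that
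\begin{equation}\label{eq:intensity}
\int_\cX\sum_{\gamma\in\Gamma}\varphi(\gamma)\,d\PP(\Gamma)=D(\PP)\int_G\varphi\,d\mu,\qquad\varphi\in C_c(G).
\end{equation}
In particular, $D(\PP)$ is weak$^*$-continuous in $\PP$. The next lemma is of a known type, compare \cite{ER}.

\begin{lemma}\label{lem:folner}
If $G$ is amenable and $\Lambda\in\cX$, then each of $D^-(\Lambda)$ and $D^+(\Lambda)$ is the intensity of an invariant probability measure on $\cX$.
\end{lemma}
\begin{proof}
Pass to a subsequence and choose $x_n\in G$ such that $\#(\Lambda\cap x_nF_n)/\mu(F_n)$ tends to the density in question. Let $\PP_n$ be the image of the normalized Haar measure on $x_nF_n$ under $y\mapsto y^{-1}\Lambda$. Any weak$^*$ cluster point $\PP$ of $(\PP_n)$ is invariant, since $\mu(F_nz\triangle F_n)/\mu(F_n)\to0$ for all $z\in G$.

Take $0\le\varphi\in C_c(G)$ with support in $U$ and integral $1$. Then
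\[
\int_\cX\sum_{\gamma\in\Gamma}\varphi(\gamma)\,d\PP_n(\Gamma)=\frac1{\mu(F_n)}\sum_{\lambda\in\Lambda}\int_{x_nF_n}\varphi(y^{-1}\lambda)\,d\mu(y).
\]
The last integral lies in $[0,1]$, and it equals $1_{x_nF_n}(\lambda)$ unless $\lambda\in x_n\partial_UF_n$. By \eqref{eq:sampling}, the number of these exceptional $\lambda$ is $O(\mu(\partial_{U^2}F_n))=o(\mu(F_n))$. So $D(\PP)$ is the given density.
\end{proof}

\subsection{Riesz bases as weak limits}

\begin{proposition}\label{prop:critical}
Let $\PP$ be an invariant probability measure on $\cX$. Then $D(\PP)\ge d_\pi$ if $\cX=\mathcal F$, and $D(\PP)\le d_\pi$ if $\cX=\mathcal R$. In either case, if $D(\PP)=d_\pi$, then $\pi(\Gamma)g$ is a Riesz basis for $\PP$-almost every $\Gamma$.
\end{proposition}
\begin{proof}
For a Borel set $E\subseteq\cX$, the measure
\[
\Omega\mapsto\int_\cX\#\{\gamma\in\Gamma\cap\Omega:\gamma^{-1}\Gamma\in E\}\,d\PP(\Gamma)
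\]
on $G$ is left invariant and locally finite. Hence it equals $\PP_0(E)\mu$ for a number $\PP_0(E)$. This defines a measure $\PP_0$ on $\cX$, the Palm measure, of total mass $D(\PP)$. For Borel functions $\Phi\ge0$ it satisfies
\begin{equation}\label{eq:palm}
\int_\cX\sum_{\gamma\in\Gamma}\Phi(\gamma,\gamma^{-1}\Gamma)\,d\PP(\Gamma)=\int_\cX\int_G\Phi(x,\Gamma)\,d\mu(x)\,d\PP_0(\Gamma).
\end{equation}

The spectrum of $S_\Gamma$ lies in $\{0\}\cup[A,B]$. Let $\theta(0)=0$ and $\theta(t)=t^{-1/2}$ on $[A,B]$, and put $u_\Gamma=\theta(S_\Gamma)g$. By Lemma~\ref{lem:compact} and polynomial approximation, $u_\Gamma$ is a Borel function of $\Gamma$. The vectors
\begin{equation}\label{eq:parseval}
\pi(\gamma)u_{\gamma^{-1}\Gamma}=\theta(S_\Gamma)\pi(\gamma)g,\qquad\gamma\in\Gamma,
\end{equation}
form a Parseval frame for the closed span of $\pi(\Gamma)g$. Let $P_\Gamma$ be the projection onto this span. For a unit vector $f$, apply \eqref{eq:palm} to $\Phi(x,\Gamma)=|\langle f,\pi(x)u_\Gamma\rangle|^2$. By \eqref{eq:OR},
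\begin{equation}\label{eq:trace}
\int_\cX\|P_\Gamma f\|^2\,d\PP(\Gamma)=d_\pi^{-1}\int_\cX\|u_\Gamma\|^2\,d\PP_0(\Gamma).
\end{equation}

If $\cX=\mathcal R$, the vectors \eqref{eq:parseval} are orthonormal, so $\|u_\Gamma\|=1$ for $\PP_0$-almost every $\Gamma$. Then \eqref{eq:trace} gives $D(\PP)\le d_\pi$. In the case of equality, let $f$ run through an orthonormal basis to see that $P_\Gamma=I$ almost surely.

If $\cX=\mathcal F$, the left side of \eqref{eq:trace} equals $1$. By \eqref{eq:palm}, every compact $\Omega\subseteq G$ then satisfies
\[
\int_\cX\sum_{\gamma\in\Gamma\cap\Omega}\big(1-\|S_\Gamma^{-1/2}\pi(\gamma)g\|^2\big)\,d\PP(\Gamma)=\mu(\Omega)\big(D(\PP)-d_\pi\big).
\]
All terms on the left are nonnegative, so $D(\PP)\ge d_\pi$. In the case of equality, \eqref{eq:parseval} is almost surely a Parseval frame of unit vectors, that is, an orthonormal basis.
\end{proof}

\section{Balian-Low type theorems}\label{sec:BL}

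\subsection{Non-existence of Riesz bases}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Suppose that $\CS$ is a Riesz basis.

\textbf{Step 1.} \emph{(Reductions).}
Invertibility of $C_{g,\Lambda}$ is stable under small perturbations, so by \eqref{eq:bessel} we may assume that $g\in\mathcal G_\pi$. We may replace $G$ by $\widetilde G$, divide by the compact kernel of $\pi$, or pass to a finite cover. In each case we lift or project the points of $\Lambda$. This preserves $\mathcal G_\pi$, the hypotheses on $G$, and the Riesz basis property.

After the first two operations, $\pi$ is an ordinary faithful representation. Then $G$ is a Lie group. Indeed, by the Gleason--Yamabe theorem, $G/C$ is a Lie group for some compact normal subgroup $C$. The connected group $G$ acts trivially on the discrete dual of $C$, so $\pi|_C$ is a multiple of one finite-dimensional representation. That representation is faithful. Hence $C$ is a Lie group, and so is $G$.

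Next we pass to the cover that Theorem~\ref{thm:degree} provides for the conjugate representation $\rho=\bar\pi$. By \eqref{eq:bessel}, $\Lambda$ is relatively separated. By \eqref{eq:g2} and one more perturbation, we may assume that
\[
g=\sum_{i=1}^m\pi(k_i)h_i,\qquad k_i\in C_c(G),\ h_i\in\Hpi.
\]

\textbf{Step 2.} \emph{(A coefficient algebra).}
Add an index $*$ to $\Lambda$, put $\Lambda_*=\Lambda\sqcup\{*\}$, and let $e_{ab}$ be the matrix units on $\ell^2(\Lambda_*)$. For $\varphi\in C_c(G)$ define functions $G\to\cK(\ell^2(\Lambda_*))$ by
\[
\phi(\varphi)(x)=\sum_{\lambda\in\Lambda}\varphi(\lambda^{-1}x)e_{\lambda\lambda},\qquad
b(\varphi)(x)=\sum_{\lambda\in\Lambda}\varphi(\lambda^{-1}x)e_{\lambda*}.
\]
Since $\Lambda$ is relatively separated, the number of nonzero terms is bounded in terms of $\supp\varphi$ alone. Let $\cB$ be the $C^*$-algebra generated by these functions and the constant $e_{**}$, with the supremum norm. Right translation makes $\cB$ and $C_0(G)$ into $G$-algebras. We obtain equivariant $*$-homomorphisms
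\[
\phi:C_0(G)\to\cB\qquad\text{and}\qquad\iota:\C\to\cB,\quad\iota(1)=e_{**}.
\]
We use the same letters for the induced maps of reduced crossed products.

Let $\cB$ act on $L^2(G,\ell^2(\Lambda_*))$ pointwise, and let $G$ act by right translation. This is the regular representation induced from the evaluation $\ev:\cB\to\cK(\ell^2(\Lambda_*))$ at $e$. It is faithful on $\cB\rtimes_rG$, because the translates of $\ev$ separate the points of $\cB$. We realize $C_r^*(G)$ and $C_0(G)\rtimes_rG$ on $L^2(G)$ in the same way.

\textbf{Step 3.} \emph{(Two equivalent projections).}
The map $f\otimes\bar h\mapsto d_\pi^{1/2}V_hf$ identifies $\Hpi\otimes\overline{\Hpi}$ with the $\bar\pi$-isotypic part of the right regular representation. The ideal $J_{\bar\pi}$ acts on this part as $1\otimes\cK(\overline{\Hpi})$ and annihilates its complement. Hence $V_{h'}V_h^*\in J_{\bar\pi}$ for all $h,h'\in\Hpi$. Fix $h$ with $\|h\|^2=d_\pi$. Then $V_h$ is an isometry, and $p=V_hV_h^*$ represents $[\bar\pi]$.

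Fix $\psi\in C_c(G)$ with $\|\psi\|_{L^2}=1$. For $k\in C_c(G)$ put $\varphi_{k,y}(x)=\psi(x)\overline{k(xy)}$. The function $y\mapsto\varphi_{\psi,y}$ defines an element $q\in C_0(G)\rtimes_rG$, namely the projection onto $\C\psi$. Its image is $\phi(q)=WW^*$, where $W$ is the isometry
\[
W:\ell^2(\Lambda)\to L^2(G,\ell^2(\Lambda_*)),\qquad We_\lambda=\psi(\lambda^{-1}\cdot)\otimes e_\lambda.
\]
Similarly, $y\mapsto b(\varphi_{k,y})$ belongs to $C_c(G,\cB)$. It defines the element $T_k\in\cB\rtimes_rG$ given by
\[
T_kF=\sum_{\lambda\in\Lambda}\langle F_*,k(\lambda^{-1}\cdot)\rangle\,We_\lambda,
\]
where $F_*\in L^2(G)$ is the component of $F$ with index $*$. Put $T=\sum_iT_{k_i}\,\iota(V_{h_i}V_h^*)\in\cB\rtimes_rG$. Since $\langle V_{h_i}f,k_i(\lambda^{-1}\cdot)\rangle=\langle f,\pi(\lambda)\pi(k_i)h_i\rangle$, we have
\[
TF=W\,C_{g,\Lambda}\,V_h^*F_*.
\]
As $C_{g,\Lambda}$ is invertible, $T$ has closed range, with initial projection $\iota(p)$ and final projection $\phi(q)$. The partial isometry in its polar decomposition therefore belongs to $\cB\rtimes_rG$. Thus $\iota_*[p]=\phi_*[q]$ in $K_0(\cB\rtimes_rG)$.

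\textbf{Step 4.} \emph{(Conclusion).}
Apply $\ev_*\circ\delta_\cB$ to this identity. Naturality gives
\[
(\ev\circ\iota)_*\,\delta_\C[\bar\pi]=(\ev\circ\phi)_*\,\delta_{C_0(G)}[q]\qquad\text{in }K_0\big(\cK(\ell^2(\Lambda_*))\big)=\Z.
\]
The left side is nonzero by Theorem~\ref{thm:degree}, since $e_{**}$ has rank one.

On the other hand, $\ev\circ\phi$ factors through the map $C_0(G)\to c_0(\Lambda)$, $\varphi\mapsto(\varphi(\lambda^{-1}))_\lambda$. The components of the induced map into $K_0(c_0(\Lambda))=\bigoplus_\Lambda\Z$ come from point evaluations. In a connected noncompact manifold, every point is the origin of a proper ray, so every point evaluation of $C_0(G)$ is homotopic to zero. Hence the right side vanishes, which is a contradiction.
\end{proof}

\subsection{Strict density inequalities}
The following form of the strict inequalities does not need amenability.

\begin{theorem}\label{thm:intensity}
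Let $G$, $\pi$, $g$ be as in Theorem~\ref{thm:main} and let $0<A\le B$. There exists $\varepsilon>0$ such that $D(\PP)\ge d_\pi+\varepsilon$ for all invariant probability measures $\PP$ on $\mathcal F$, and $D(\PP)\le d_\pi-\varepsilon$ for all those on $\mathcal R$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:main}(i), the inequalities of Proposition~\ref{prop:critical} are strict for each $\PP$. The invariant probability measures on $\cX$ form a weak$^*$-compact set, on which the intensity is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
Combine Theorem~\ref{thm:intensity} with Lemma~\ref{lem:folner}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(i) Regard the cosets $x\Lambda$ as points of $\cX$. The invariant probability measure on $G/\Lambda$ then gives one on $\cX$. By Weil's formula its intensity is $\vol(G/\Lambda)^{-1}$, and Theorem~\ref{thm:intensity} applies.

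(ii) The identity component of the automorphism group of the domain is noncompact and semisimple. It acts on the Bergman space by a projective holomorphic discrete series representation. The reproducing kernel at a base point is finite under the maximal compact subgroup that fixes this point, and hence it is a smooth vector. Up to scalars of constant modulus, its orbit consists of all normalized reproducing kernels. Now apply Theorem~\ref{thm:main}(i).
\end{proof}

Integrability of $g$ does suffice when the right translates of $\Lambda$ are under control.

\begin{corollary}\label{cor:integrable}
Let $G$ and $\pi$ be as in Theorem~\ref{thm:main}. Suppose that $g\neq0$, that $V_gg\in L^1(G)$, and that $\sup_{y\in G}\rel(\Lambda y)<\infty$. Then $\CS$ is not a Riesz basis. If $G$ is amenable, then \eqref{eq:frame} and \eqref{eq:riesz} hold with strict inequalities.
\end{corollary}

The condition on $\Lambda$ holds for subsets of cocompact lattices. By \eqref{eq:bessel}, it holds for every frame and Riesz sequence if $G$ is abelian.

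\begin{proof}
Choose a bounded $k_0$ of compact support with $h=\pi(k_0)g\ne0$. Then $V_hg\in L^1(G)$, and $g=\pi(k)h$ with $k=d_\pi\|h\|^{-2}V_hg$. For a compact set $\Omega$, the vector $g'=\pi(k1_\Omega)h$ lies in $\mathcal G_\pi$, and
\[
\|C_{g,\Lambda}-C_{g',\Lambda}\|\le\|k1_{G\setminus\Omega}\|_{L^1}\sup_{y\in G}\|C_{h,\Lambda y}\|.
\]
The supremum is finite by \eqref{eq:bessel}. For large $\Omega$, the system $\pi(\Lambda)g'$ therefore inherits the frame or Riesz property of $\CS$. Apply Theorem~\ref{thm:main} to $g'$.
\end{proof}

\subsection{Necessity of the hypotheses}
The first example is the offset QAM system of signal processing \cite{Bol}, a relative of the Wilson bases \cite{DJJ}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(i)]
Let $G_0=\R^2\times\T$ be the reduced Heisenberg group, with the representation $\eta(x,\omega,z)f(t)=ze^{2\pi i\omega t}f(t-x)$ and the automorphism $\kappa(x,\omega,z)=(x,-\omega,\bar z)$. Let $G=G_0\rtimes_\kappa\Z/2\Z$. It acts on $L^2(\R)\oplus L^2(\R)$, with $G_0$ acting by $\eta\oplus(\eta\circ\kappa)$ and $\Z/2\Z$ by the flip. The two summands are inequivalent, so this representation $\pi$ is irreducible. It is also square-integrable.

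Choose a real, even $\varphi\in C^\infty(\R)$ with support in $[-\frac12,\frac12]$ and $\sum_n\varphi(t-n/2)^2=2$. Then $\|\varphi\|_{L^2}=1$. Put
\[
g=2^{-1/2}(\varphi,\varphi),\qquad\Lambda=\{(n/2,m,i^{m+n}):m,n\in\Z\}.
\]
The system $\CS$ consists of the unit vectors $2^{-1/2}(\varphi_{m,n},\overline{\varphi_{m,n}})$, where $\varphi_{m,n}(t)=i^{m+n}e^{2\pi imt}\varphi(t-n/2)$. Summing the Fourier series in $m$ shows that the diagonal blocks of its frame operator equal $I$. In the same way,
\[
\sum_{m,n}\langle f,\overline{\varphi_{m,n}}\rangle\varphi_{m,n}(t)=\sum_{k\in\Z}f\big(k+\tfrac12-t\big)\sum_{n\in\Z}(-1)^n\varphi\big(t-\tfrac n2\big)\varphi\big(t-\tfrac{2k+1-n}2\big).
\]
The inner sum changes sign under $n\mapsto2k+1-n$, so it vanishes. Thus the off-diagonal blocks are zero. Hence $\CS$ is a Parseval frame of unit vectors, that is, an orthonormal basis. Lemma~\ref{lem:folner} and Proposition~\ref{prop:critical} give $D^\pm(\Lambda)=d_\pi$.
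\end{proof}

The second example is a standard wavelet basis for a dilation of determinant $2$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(ii)]
Let $J(x,y)=(-y,2x)$. Since $J^2=-2I$, the algebra $\R[J]$ is isomorphic to $\C$. The group $G=\R^2\rtimes\R[J]^\times$ is connected and non-unimodular. The dual action of $\R[J]^\times$ is free and transitive off the origin, so the natural representation of $G$ on $L^2(\R^2)$ is irreducible and square-integrable. Schwartz functions are smooth vectors.

Let $\varphi,\psi\in\mathcal S(\R)$ be Meyer's scaling function and wavelet \cite{Meyer}. The associated spaces $V_{j+1}=V_j\oplus W_j$ are invariant under reflection. The integer translates of $g=\psi\otimes\varphi$ form an orthonormal basis of $W_0\otimes V_0$. The unitary $f\mapsto\sqrt2\,f\circ J$ maps $W_j\otimes V_j$ onto $V_{j+1}\otimes W_j$, and the latter onto $W_{j+1}\otimes V_{j+1}$. These spaces, for $j\in\Z$, decompose $L^2(\R^2)$ orthogonally. Hence the orbit of $g$ contains an orthonormal basis.
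\end{proof}

Part (iii) applies, for example, to the homogeneous group with brackets $[X_5,X_4]=X_2$ and $[X_5,X_2]=[X_4,X_3]=X_1$, where $X_1,\dots,X_5$ have weights $3,2,2,1,1$. The proof uses Oussa's method \cite{Oussa} of storing vectors in the tail of $g$ and retrieving them by conjugation. We modify it to obtain an integrable vector and a basis. For earlier frames of density zero, see \cite{BvV}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(iii)]
Matrix coefficients of smooth vectors are Schwartz functions on $G$ \cite[Theorem~4.5.11]{CG}. In particular, all matrix coefficients vanish at infinity on $G$. Choose $X,Y$ in the Lie algebra of $N$ such that $[X,Y]$ is not central, and put $x_s=\exp(sX)$, $y_t=\exp(tY)$. Modulo the center, $e^{-t\operatorname{ad}Y}X$ is a nonconstant polynomial in $t$. Hence, for $s\ne0$,
\begin{equation}\label{eq:escape}
y_t\to\infty\quad\text{and}\quad y_{-t}x_sy_t\to\infty\quad\text{in }G\text{ as }|t|\to\infty.
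\end{equation}
Fix a smooth unit vector $w_0$, a sequence $(f_j)_{j\ge1}$ of smooth vectors with dense span, and a proper left-invariant metric on $G$. Put $\|v\|_1=\|V_{w_0}v\|_{L^1}$, $t_0=0$, $c_0=1$ and $\epsilon=1/6$.

\textbf{Step 1.} \emph{(Recursive construction).}
For $j\ge1$ we choose a smooth unit vector $w_j$, a finite set $I_j\subset\R$, a number $t_j$, and smooth orthonormal vectors $e_{j,s}$, $s\in I_j$. We use the notation
\begin{gather*}
c_j=2(\#I_j)^{-1/2},\qquad\lambda_{j,s}=x_sy_{t_j},\qquad v^i_{j,s}=\pi(\lambda_{j,s}y_{-t_i})w_i,\\
E_j=\Big\{\sum_sa_se_{j,s}:\sum_sa_s=0\Big\},\qquad H_j=\bigoplus_{i=1}^j(\C w_i\oplus E_i),\qquad H_0=\{0\}.
\end{gather*}
First choose $w_j\perp H_{j-1}$ such that $f_j\in H_{j-1}+\C w_j$. Next choose $I_j$ disjoint from the earlier sets, so large and so close to $0$ that
\begin{equation}\label{eq:choice}
c_j(1+\|w_j\|_1)\le\epsilon2^{-j},\qquad\|\pi(x_s)w_j-w_j\|\le\epsilon2^{-j}\quad(s\in I_j).
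\end{equation}

To choose $t_j$, consider the finitely many inner products
\[
\langle v^i_{k,s},v^i_{l,s'}\rangle,\qquad(k,s)\ne(l,s'),\quad i\notin\{k,l\},\quad\max\{i,k,l\}=j,
\]
where $i\ge0$. Each is a matrix coefficient of $w_i$ at the point $y_{t_i-t_l}x_{s-s'}y_{t_k-t_i}$, and $s\ne s'$. By \eqref{eq:escape}, this point tends to infinity as $t_j\to\infty$. Moreover, $v^0_{j,s}\to0$ weakly. For large $t_j$ we can therefore arrange the following.
\begin{enumerate}[(a)]
\item The squared moduli of these inner products have sum at most $2^{-j}$.
\item In $G$, the points $\lambda_{j,s}$ have distance at least $j$ from each other and from all earlier points.
\item There are smooth orthonormal vectors $e_{j,s}$, orthogonal to $w_1,\dots,w_j$ and to all earlier $e_{i,s'}$, with $\sum_s\|e_{j,s}-v^0_{j,s}\|^2\le\epsilon^22^{-j}$.
\end{enumerate}
For (c), apply the Gram--Schmidt process. This completes the recursion. By the choice of the $w_j$, we have $\Hpi=\bigoplus_{j\ge1}(\C w_j\oplus E_j)$.

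\textbf{Step 2.} \emph{(The vector and the index set).}
Let $\Lambda\subset G$ consist of the images of all $\lambda_{j,s}$. By (b), for every $r$ it is the union of a finite set and an $r$-separated set. Hence $D^+(\Lambda)=0$. Put
\[
g=\sum_{i\ge0}c_i\pi(y_{-t_i})w_i.
\]
By \eqref{eq:choice}, $\|g\|_1<\infty$. The reproducing formula gives $\|V_gg\|_{L^1}\le d_\pi\|g\|_1^2<\infty$.

\textbf{Step 3.} \emph{(The basis property).}
Let $T_0:\ell^2(\Lambda)\to\Hpi$ send the basis vector with index $(j,s)$ to $e_{j,s}+c_jw_j$. It maps the sequences on $I_j$ with sum zero isometrically onto $E_j$. It maps the normalized constant sequence on $I_j$ to $u_j+2w_j$, where $u_j=(\#I_j)^{-1/2}\sum_se_{j,s}$. The $u_j$ are orthonormal and orthogonal to every $E_i$, so they lie in the closed span of $(w_i)_{i\ge1}$. Thus $T_0$ is the direct sum of a unitary and of an operator of the form $2W_1+W_2$, with $W_1$ unitary and $W_2$ isometric. Hence $T_0$ is invertible and $\|T_0^{-1}\|\le1$.

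Finally,
\[
\pi(\lambda_{j,s})g-(e_{j,s}+c_jw_j)=(v^0_{j,s}-e_{j,s})+c_j(\pi(x_s)w_j-w_j)+\sum_{i\ge1,\,i\ne j}c_iv^i_{j,s}.
\]
By (c) and \eqref{eq:choice}, the first two terms define operators on $\ell^2(\Lambda)$ of Hilbert--Schmidt norm at most $\epsilon$ and $2\epsilon$. By (a), for each fixed $i$ the Gram matrix of $(v^i_{j,s})_{j\ne i,\,s\in I_j}$ has norm at most $2$. So the third term defines an operator of norm at most $2\sum_{i\ge1}c_i\le2\epsilon$. Altogether $\|C_{g,\Lambda}^*-T_0\|\le5\epsilon<1$, and $\CS$ is a Riesz basis.
\end{proof}

\appendix

\section{Discrete series and the radical}\label{app:radical}

In both appendices, $G$ is a connected unimodular Lie group with radical $R$, nilradical $N$ and maximal compact subgroup $K$. Lie algebras are denoted by the corresponding German letters. The maximal compact subgroup $T$ of $N$ is a torus that is central in $G$. The quotient $N/T$ is simply connected, and $[\mf g,\mf r]\subseteq\mf n$. Representations are ordinary ones unless they are called projective.

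\subsection{Dirac induction}
Let $\mf p$ be a $K$-invariant complement of $\mf k$ in $\mf g$ and let $n=\dim\mf p$. Assume that $K\to\mathrm{SO}(\mf p)$ lifts to the spin group. This can be achieved by passing to a finite cover, because $K\hookrightarrow G$ is a homotopy equivalence. For every $G$-algebra $\cB$, Dirac induction is a homomorphism
\[
\DInd_\cB:K^K_n(\cB)\to K_0(\cB\rtimes_rG)
\]
that is natural in $\cB$. For $\cB=\C$, its domain is the representation ring of $K$ if $n$ is even, and zero if $n$ is odd. We use two known theorems.

\begin{theorem}[Kasparov \cite{Kas}; Chabert, Echterhoff and Nest \cite{CEN}]\label{thm:CK}
The map $\DInd_\cB$ is bijective if $G$ is amenable, and also if $\cB=\C$.
\end{theorem}

In particular, $n$ is even if $G$ has a discrete series representation $\rho$. The Plancherel trace induces a homomorphism $\tau:K_0(C_r^*(G))\to\R$ with $\tau[\rho]=d_\rho>0$. Let
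\[
\Theta(X,Y)=-[X,Y]_{\mf k},\qquad X,Y\in\mf p,
\]
be the curvature of the invariant connection on $G\to G/K$ defined by $\mf p$.

\begin{theorem}[Connes and Moscovici \cite{CM}; see also \cite{Wang}]\label{thm:CM}
Let $n$ be even and let $V$ be a finite-dimensional representation of $K$. Up to a nonzero normalization that does not depend on $V$, the number $\tau(\DInd_\C[V])$ is the component in $\Lambda^n\mf p^*\cong\R$ of
\[
\widehat A(\Theta)\wedge\operatorname{tr}_V\exp\Big(\frac i{2\pi}\Theta\Big).
\]
Here $\widehat A(\Theta)$ is the Chern--Weil $\widehat A$-form of the $K$-module $\mf p$.
\end{theorem}

The complement $\mf p$ is at our disposal. Indeed, another choice changes the form by the differential of an invariant form, and by unimodularity such a differential vanishes in top degree.

\begin{lemma}\label{lem:novector}
If $G$ has a discrete series representation, then it has no closed normal subgroup isomorphic to $\R^k$ with $k\ge1$.
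\end{lemma}
\begin{proof}
The Lie algebra $\mf a$ of such a subgroup is a nonzero ideal with $\mf a\cap\mf k=0$. Pass to a finite cover as above and choose $\mf p\supseteq\mf a$. Then $\Theta(X,\cdot)=0$ for $X\in\mf a$, so every Chern--Weil form vanishes in degree $n$. By Theorems~\ref{thm:CK} and \ref{thm:CM}, $\tau=0$. This contradicts $\tau[\rho]>0$.
\end{proof}

\subsection{Restriction to the radical}
We use the following part of Mackey's theory \cite{Mackey}. Suppose that an irreducible representation $\rho$ restricts on a closed normal subgroup $A$ to a multiple of an irreducible representation $\eta$. Then
\begin{equation}\label{eq:mackey}
\rho\cong\widetilde\eta\otimes\rho',
\end{equation}
where $\widetilde\eta$ is a projective representation of $G$ that extends $\eta$, and $\rho'$ is an irreducible projective representation of $G/A$.

The next result is close to Anh's structure theory \cite{Anh}. We give a direct proof of the form that we need.

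\begin{proposition}\label{prop:radical}
If $\rho$ is a discrete series representation of $G$, then $\rho|_R$ is a multiple of a discrete series representation $\rho_0$ of $R$. Moreover, $G/R$ has finite center.
\end{proposition}
\begin{proof}
A Levi subgroup of $G$ covers $G/R$. Its image under $\operatorname{Ad}_G$ is a connected linear semisimple group, and so has finite center. Hence the image of $Z(G)$ has finite index in the discrete group $Z(G/R)$. Since $Z(G)$ is compact, $Z(G/R)$ is finite.

The restriction $\rho|_R$ is contained in a multiple of $L^2(R)$. It therefore remains to show that $\rho|_R$ is a multiple of an irreducible representation. We use induction on $\dim G$, and we may assume that $\rho$ is faithful. Then $T$ acts by a faithful character $\chi$. If $N=T$, then $[\mf r,\mf r]$ is central, so $R=N=T$ and we are done.

Otherwise, choose an ideal $\mf a$ of $\mf g$ that is minimal subject to $\mf t\subsetneq\mf a\subseteq\mf n$. The $G$-module $\mf v=\mf a/\mf t$ is irreducible, so $N$ acts trivially on it by Engel's theorem. The connected subgroup $A$ with Lie algebra $\mf a$ is closed and normal, and $A/T\cong\mf v$. By Lemma~\ref{lem:novector}, $T$ is nontrivial, so $\chi:T\to\T$ is an isomorphism. The bracket $\mf v\times\mf v\to\mf t$ is $G$-invariant, and hence it is nondegenerate or zero.

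\textbf{Case 1.} \emph{(The bracket is nondegenerate).}
Here $A$ is a reduced Heisenberg group. By the Stone--von Neumann theorem, $\rho|_A$ is a multiple of a discrete series representation $\eta$. Write $\rho$ as in \eqref{eq:mackey}. For unit vectors $u,v$, integration over the cosets of $A$ gives
\[
\int_G|\langle\rho(x)(u\otimes v),u\otimes v\rangle|^2\,dx=d_\eta^{-1}\int_{G/A}|\langle\rho'(\dot x)v,v\rangle|^2\,d\dot x,
\]
so $\rho'$ is square-integrable. The group $G/A$ is unimodular, because $G$ acts symplectically on $\mf v$. Its central extension defined by $\rho'$ has dimension $\dim G-\dim\mf v$. By induction, $\rho'(R)''$ is a type I factor. Hence so is $\rho(R)''=\mathcal L(\cH_\eta)\mathbin{\bar\otimes}\rho'(R)''$, which is the claim.

\textbf{Case 2.} \emph{(The group $A$ is abelian).}
The group $G$ acts on the affine space $Y=\{\xi\in\widehat A:\xi|_T=\chi\}$, with irreducible linear part $\mf v^*$. There is no fixed point $\xi$, since $\ker\xi\cong\mf v$ would contradict Lemma~\ref{lem:novector}.

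We claim that $R$ is transitive on $Y$. Suppose that it is not. By irreducibility, a connected normal subgroup that acts by translations acts transitively or trivially. So $N$ acts trivially. Since $[\mf g,\mf r]\subseteq\mf n$, the affine vector fields on $Y$ defined by $\mf r$ are then $G$-invariant. By Schur's lemma, the linear part of each is zero or invertible. In the invertible case, the unique zero of the field would be a fixed point. Thus $R$ acts by translations, and hence trivially. But an affine action of the semisimple algebra $\mf g/\mf r$ has a fixed point by Whitehead's lemma. This proves the claim.

Fix $\xi\in Y$, let $H$ be its stabilizer, and put $A_0=\ker\xi$. Then $G=RH$. Both $H$ and $H\cap R$ are connected, because $Y$ is simply connected. Since $H/(H\cap R)\cong G/R$, the radical of $H$ is $H\cap R$. As $H$-modules, $\mf g/\mf h\cong\mf v^*$ and $\mf a_0\cong\mf v$. Therefore $H/A_0$ is unimodular.

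By the imprimitivity theorem, $\Ind_H^G$ is an equivalence between the representations of $H$ on which $A$ acts by $\xi$ and the representations of $G$ on which $T$ acts by $\chi$. Write $\rho=\Ind_H^G\rho'$. Now $\rho$ is contained in
\[
\Ind_T^G\chi\cong\int_Y^\oplus\Ind_A^G\xi'\,d\xi',
\]
which by transitivity is a multiple of $\Ind_H^G(\Ind_A^H\xi)$. Hence $\rho'\subseteq\Ind_A^H\xi\subseteq L^2(H/A_0)$. By induction, applied to $H/A_0$, the restriction $\rho'|_{H\cap R}$ is a multiple of an irreducible representation. The same equivalence, now for the group $R$, shows that so is $\rho|_R\cong\Ind_{H\cap R}^R(\rho'|_{H\cap R})$.
\end{proof}

\section{Proof of Theorem \ref{thm:degree}}\label{app:degree}

Let $\rho_0$ be as in Proposition~\ref{prop:radical} and put $M=RK$. Then $M/R$ is a maximal compact subgroup of the semisimple group $G/R$, whose center is finite. Thus $X=G/M$ is a symmetric space of noncompact type, or a point. The group $M$ is connected, amenable and unimodular. After passing to a finite cover of $G$, we may assume that the actions of $M$ on $\mf g/\mf m$ and of $K$ on $\mf m/\mf k$ lift to the spin groups. We construct $\delta_\cB$ by descending first from $G$ to $M$ and then from $M$ to $K$. The multiplicity of an irreducible $\sigma$ in a representation $\eta$ is denoted by $[\eta:\sigma]$.

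\textbf{Step 1.} \emph{(Restriction to $M$).}
Let $\Sigma$ be the set of classes of irreducible representations of $M$ whose restriction to $R$ is a multiple of $\rho_0$. Every $\sigma\in\Sigma$ belongs to the discrete series. Indeed, let $v$ be a unit vector in an irreducible $R$-subspace. The integral of $|\langle\sigma(\cdot)v,v\rangle|^2$ over each coset of $R$ is at most $d_{\rho_0}^{-1}$, and $M/R$ is compact.

By \eqref{eq:mackey}, $\rho\cong\widetilde\rho_0\otimes\rho'$. The projective representation $\rho'$ lifts to an irreducible unitary representation of the universal cover of $G/R$. By Harish-Chandra's admissibility theorem \cite{HC}, its restriction to $M/R$ is a direct sum of finite-dimensional irreducibles with finite multiplicities. Consequently, if $E$ is a finite-dimensional representation of $M/R$, then $E^*\otimes\rho|_M$ is a direct sum of members of $\Sigma$ with finite multiplicities.

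In particular, $\Sigma\ne\emptyset$. By Theorem~\ref{thm:CK}, both $\dim G/K$ and $\dim M/K$ are even, and hence so is $\dim X$. Let $S=S^+\oplus S^-$ be the graded spinor module of $\mf g/\mf m$. The connected group $R$ acts trivially on it.

\textbf{Step 2.} \emph{(Reciprocity).}
Let $E$ be as in Step 1 and let $\sigma$ be an irreducible representation of $M$. We claim that
\begin{equation}\label{eq:frobenius}
\big[\Ind_M^G(E\otimes\sigma):\rho\big]=
\begin{cases}
[E^*\otimes\rho|_M:\sigma]<\infty,&\sigma\in\Sigma,\\
0,&\sigma\notin\Sigma.
\end{cases}
\end{equation}

The restriction of $\Ind_M^G(E\otimes\sigma)$ to $R$ is a direct integral of multiples of $G$-conjugates of $\sigma|_R$. If the left side of \eqref{eq:frobenius} is nonzero, then $p_{\rho_0}\in C_r^*(R)=C^*(R)$ acts nontrivially in one of these conjugates. The class of $\rho_0$ is $G$-invariant, so $\sigma|_R$ contains $\rho_0$. The $\rho_0$-isotypic subspace is $M$-invariant, and hence $\sigma\in\Sigma$.

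Now let $\sigma\in\Sigma$. Consider the representation $\Ind_M^G(E\otimes L^2(M))\cong L^2(G)\otimes E$ of $G\times M$. On the right side, $G$ acts by left translation, and $M$ acts by right translation tensored with $E$. The first description shows that the $\bar\sigma$-isotypic part for $M$ is $\Ind_M^G(E\otimes\sigma)\boxtimes\bar\sigma$. The second shows that the $\rho$-isotypic part for $G$ is $\rho\boxtimes(\bar\rho|_M\otimes E)$. So both sides of \eqref{eq:frobenius} equal the multiplicity of $\rho\boxtimes\bar\sigma$.

\textbf{Step 3.} \emph{(From $G$ to $M$).}
This step adapts the argument of \cite[Section~2]{Laf}. We use Kasparov's Dirac and dual Dirac elements of $X$ \cite[Sections~4 and 5]{Kas}. By means of the invariant spin structure, they become classes
\[
\alpha\in KK^G(C_0(X),\C),\qquad\beta\in KK^G(\C,C_0(X)).
\]
The class $\alpha$ is represented on the $L^2$-sections of $G\times_MS^*$, and $\beta$ on the $C_0$-sections of $G\times_MS$. We will not need the operators. Since $R$ is amenable, $\beta\otimes_{C_0(X)}\alpha$ is the $\gamma$-element of $G$ \cite[Section~5]{Kas}. By \cite{CEN}, it acts as the identity on $K_0(C_r^*(G))$.

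Descent and the Morita equivalence of $(\cB\otimes C_0(X))\rtimes_rG$ with $\cB\rtimes_rM$ turn $\beta$ and $\alpha$ into natural homomorphisms
\[
b_\cB:K_0(\cB\rtimes_rG)\to K_0(\cB\rtimes_rM),\qquad a_\cB:K_0(\cB\rtimes_rM)\to K_0(\cB\rtimes_rG),
\]
and $a_\C\circ b_\C$ is the identity. For $\sigma\in\Sigma$ put
\[
m_\sigma=[(S^+)^*\otimes\rho|_M:\sigma]-[(S^-)^*\otimes\rho|_M:\sigma]\in\Z.
\]

The map $b_\C$ is given by a Kasparov $(C_r^*(G),C_r^*(M))$-module $(\mathcal E,F)$. Its fiber $\mathcal E\otimes_\sigma\cH_\sigma$ at an irreducible representation $\sigma$ of $M$ is $\Ind_M^G(S\otimes\sigma)$. The class $b_\C[\rho]$ is represented by $(p_\rho\mathcal E,p_\rho Fp_\rho)$. By \eqref{eq:frobenius}, the fibers of $p_\rho\mathcal E$ vanish outside $\Sigma$. By Section~\ref{sec:degree}, $\Sigma$ is the spectrum of the ideal $J=\bigoplus_{\sigma\in\Sigma}J_\sigma$. Thus $p_\rho\mathcal E$ is a Hilbert $J$-module, and $b_\C[\rho]$ comes from $K_0(J)=\bigoplus_{\sigma\in\Sigma}\Z[\sigma]$.

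The coefficient of $[\sigma]$ is the index of an odd operator on the fiber of $p_\rho\mathcal E$ at $\sigma$. That fiber is finite-dimensional, so the index is its graded dimension. By \eqref{eq:frobenius}, this is $m_\sigma$. We obtain a finite sum
\[
b_\C[\rho]=\sum_{\sigma\in\Sigma}m_\sigma[\sigma].
\]

The map $\rho_*\circ a_\C$ is given by a Fredholm module over $C_r^*(M)$. Under the imprimitivity theorem, its underlying representation corresponds to the covariant representation of $(C_0(X),G)$ on
\[
L^2(X,G\times_MS^*)\otimes\cH_\rho\cong\Ind_M^G(S^*\otimes\rho|_M).
\]
Hence it is $S^*\otimes\rho|_M$. The projection $p_\sigma$ has finite rank there, so $\rho_*a_\C[\sigma]=m_\sigma$. Therefore
\[
1=\rho_*[\rho]=\rho_*a_\C b_\C[\rho]=\sum_{\sigma\in\Sigma}m_\sigma^2.
\]
It follows that $b_\C[\rho]=\pm[\sigma]$ for a single discrete series representation $\sigma$ of $M$.

\textbf{Step 4.} \emph{(From $M$ to $K$).}
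From now on, $\DInd$ and $\tau$ refer to the amenable group $M$. By Theorem~\ref{thm:CK}, we can define the natural homomorphism
\[
\delta_\cB:K_0(\cB\rtimes_rG)\xrightarrow{\ b_\cB\ }K_0(\cB\rtimes_rM)\xrightarrow{\ \DInd_\cB^{-1}\ }K_0^K(\cB)\longrightarrow K_0(\cB),
\]
where the last arrow forgets the action of $K$. Write $[\sigma]=\DInd_\C V$ with a virtual representation $V$ of $K$. Then $\delta_\C[\rho]=\pm\dim V$, and it remains to show that $\dim V\ne0$.

The characters of the central torus $T$ decompose both $C_r^*(M)$ and the representation ring of $K$ into direct sums, and Dirac induction matches the summands. Since $[\sigma]$ lies in one summand, $T$ acts by the same character on all constituents of $V$.

We have $\mf m=\mf k+\mf r$ and $\mf k\cap\mf n=\mf t$. So we can choose a $K$-invariant complement $\mf p\subseteq\mf r$ of $\mf k$ in $\mf m$ such that $\mf n=\mf t\oplus(\mf p\cap\mf n)$. Since $[\mf p,\mf p]\subseteq\mf n$, the curvature $\Theta$ takes values in $\mf t$. Thus $\widehat A(\Theta)=1$, and $\frac i{2\pi}\Theta$ acts on all constituents of $V$ as the same scalar $2$-form $\omega$. The form in Theorem~\ref{thm:CM} is therefore $(\dim V)\,e^\omega$. Hence
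\[
0<d_\sigma=\tau(\DInd_\C V)=c\,\dim V
\]
for some constant $c$, and $\dim V\ne0$. \qed

\end{document}
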